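# Local models are pseudo-rational, and Gorenstein at Iwahori level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levin proved that his local models for Weil-restricted groups are normal with reduced special fibre. They are now known to be Cohen–Macaulay. We prove that they are globally +-regular. For these models, and for the wildly ramified models of Fakhruddin–Haines–Lourenço–Richarz, we prove pseudo-rationality at every parahoric level, as conjectured by those authors. At Iwahori level we show that all these models are Gorenstein, with canonical singularities and ample anticanonical bundle.

## 1. Introduction

By a *local model* we mean one of the following flat projective schemes over a mixed characteristic discrete valuation ring.

- **(L)** Levin's model $M_{\mathcal G}(\mu)$ for $\mathrm{Res}_{K/F}G$, where $K/F$ is any finite extension of $p$-adic fields, $G$ is tamely ramified, and $p\nmid|\pi_1(G_{\rm der})|$ [Le]. The case $K=F$ is due to Pappas–Zhu [PZ].
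- **(F)** The model $\widetilde M_{\underline{\mathcal G},\mu}$ of [FHLR]. It is defined for all reductive groups, except those with a ramified odd unitary factor when $p=2$.

The parahoric and the cocharacter $\mu$ are arbitrary. We also allow base change to any finite extension of the ring of definition or of its completed maximal unramified extension. We write $O$ for the base ring, $\pi$ for a uniformizer, $L$ for the fraction field and $k$ for the residue field.

### Previously known results

Levin's main theorem says that the models (L) are normal, that their special fibres are reduced, and that the geometric components of these fibres are normal, Cohen–Macaulay and Frobenius split. It has been strengthened as follows.

- **Cohen–Macaulayness** of the whole model was proved by He [He] for unramified groups and minuscule $\mu$, by Haines–Richarz [HR] for $p>2$, and in [FHLR] for all the models above. The remaining minuscule cases were settled by He–Schremmer–Yu [HSY], using work of Cass–Lourenço [CL].
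- **Pseudo-rationality** is proved in [FHLR] for the equal characteristic analogues. In mixed characteristic it is proved there when the special fibre is irreducible. The general case is [FHLR, Conjecture 5.20].
- **The Gorenstein property** at Iwahori level is known for unramified groups and minuscule $\mu$, by combining [He] with Brion–Polo [BP]. Peng [Pe] records this, and determines the Gorenstein levels for $\mathrm{GL}_n$ and minuscule $\mu$.

### New results

A normal Cohen–Macaulay scheme $M$ of finite type over $O$ is *pseudo-rational* if $g_*\omega_Y=\omega_M$ for every proper birational $g:Y\to M$ with $Y$ normal. If $M$ is Gorenstein and $E\subset Y$ is a prime divisor, we write $a(E)$ for the coefficient of $E$ in $K_{Y/M}$, and $v_E$ for its valuation.

A Noetherian scheme $M$ is a *splinter* if $\mathcal O_M\to g_*\mathcal O_Y$ splits for every finite surjective $g:Y\to M$. For a normal projective $O$-scheme this is global +-regularity in the sense of [B+], the mixed characteristic counterpart of global $F$-regularity.

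**Theorem A.** Every local model $M$ of Iwahori level is Gorenstein, and $\omega_{M/O}^{-1}$ is ample. It has degree one on each Schubert curve of the geometric special fibre.

**Theorem B.** Every local model is pseudo-rational. At Iwahori level, every prime divisor $E$ over $M$ satisfies
$$a(E)\ \ge\ \max\{0,\ v_E(\pi)-1\}.$$
That is, $M$ has canonical singularities and $(M,M_k)$ is log canonical.

**Theorem C.** Every local model of type (L), of any parahoric level, is globally +-regular. In particular, all its local rings are splinters.

Theorem B proves [FHLR, Conjecture 5.20]. The Iwahori hypothesis in Theorem A cannot be dropped [Pe]. We make no claim about ramified odd unitary groups at $p=2$, and we prove Theorem C only for type (L).

Theorem A follows from an Euler characteristic computation, which reduces a gluing problem to characteristic 2. Theorem B then follows by inversion of adjunction. For Theorem C we construct a family over $O[\![a,b]\!]/(ab-\pi)$. Its restriction to $b=0$ has equal characteristic, and at the generic point of $a=0$ it is a base change of $M$.

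All three theorems can be checked after completed unramified base change, which is regular and faithfully flat. **From now on $k$ is algebraically closed.** Let $d$ be the relative dimension of $M$. The case $d=0$ is trivial, so assume $d\geq1$.

## 2. Facts about Schubert varieties and local models

Let $G'$ be a reductive group over $k(\!(u)\!)$. If $p=2$, assume that its relative root system is reduced; this holds for tame groups. Fix an Iwahori subgroup, and let $W$ be the Iwahori–Weyl group.

For $w\in W$, let $S_w$ be the seminormalization of the Schubert variety in the full affine flag variety. For tame groups with $p\nmid|\pi_1(G'_{\rm der})|$ it is the Schubert variety itself. The following facts are in [FHLR, §4]; see [Fa, PR] for the split and tame cases.

**(S1)** $S_w$ is a normal Cohen–Macaulay projective variety. It is the union of the Iwahori orbits $C_x\cong\mathbb A^{\ell(x)}$ for $x\le w$, and the closure of $C_x$ is $S_x$. It is Frobenius split compatibly with all the $S_x$. Hence unions of Schubert varieties are Frobenius split, and intersections of such unions are reduced. Put $\partial S_w=S_w\setminus C_w$, with its reduced structure.

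**(S2)** A reduced expression $w=\tau s_1\cdots s_l$, with $\ell(\tau)=0$, gives a Demazure resolution $\phi:D\to S_w$ with $R\phi_*\mathcal O_D=\mathcal O_{S_w}$. It is an isomorphism over $C_w$, and the complement of $C_w$ in $D$ is a normal crossings divisor $\partial D=D_1+\dots+D_l$. The $D_i$ meet in one point, which maps to the point $S_\tau$. The curve $\Gamma_j=\bigcap_{i\ne j}D_i$ maps isomorphically onto $S_{\tau s_j}\cong\mathbb P^1$. A line bundle on $D$ is determined by its degrees on the $\Gamma_j$.

**(S3)** $S_w$ carries an ample line bundle $\mathcal L$ of degree one on every Schubert curve.

A conjugacy class of cocharacters of $G'$ determines an orbit $\{t_\lambda\}_{\lambda\in\Lambda}$ of translations under the relative Weyl group $W_0$. They have a common length $d$ and lie in one coset $\tau W_{\rm aff}$, with $\ell(\tau)=0$. Put
$$\mathrm{Adm}=\{w: w\le t_\lambda\text{ for some }\lambda\in\Lambda\},\qquad A=\bigcup_{\lambda\in\Lambda}S_{t_\lambda}.$$
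The union is taken inside a large $S_w$, so the *admissible locus* $A$ carries the bundle $\mathcal L$. Every Schubert variety in $A$ contains the point $o=S_\tau$.

**(S4)** $A$ is Cohen–Macaulay, and so are its parahoric analogues [FHLR, Theorem 1.1].

We use three properties of a local model $M$, from [Le, §§3–4] and [FHLR, §§2, 5].

**(M1)** The geometric generic fibre is a Schubert variety in an affine Grassmannian in characteristic zero. It therefore has rational singularities [Fa].

**(M2)** The special fibre is the reduced admissible locus of a group $G'$ as above, at the corresponding parahoric level. Hence $M$ is normal and Cohen–Macaulay.

**(M3)** There is a local model $M'$ of Iwahori level, of the same type, with a morphism $M'\to M$ that is an isomorphism on generic fibres. It comes from the natural map from the group scheme of an alcove to that of a facet in its closure.

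## 3. The dualizing sheaf of the admissible locus

**Theorem 3.1.** At Iwahori level, $\omega_A\cong\mathcal L^{-1}$.

Theorem A follows. Indeed, for a flat proper scheme over a local ring, both the Gorenstein property of the morphism and ampleness can be checked on the closed fibre, and the relative dualizing sheaf commutes with base change.

We first record a standard vanishing statement. Let $\mathcal H$ be ample on $A$. The Frobenius splitting embeds $H^i(A,\mathcal H^{-1})$ in $H^i(A,\mathcal H^{-p^e})$. By (S4), the latter vanishes for $i<d$ and $e\gg0$. Serre duality gives
$$H^i(A,\omega_A\otimes\mathcal H)=0\qquad(i>0).\tag{1}$$

### Combinatorics

The group $W_{\rm aff}$ is the affine Weyl group of a reduced root system $\Sigma$. The translations $t_\lambda$ preserve the set of walls, so they act on the apartment by coweights of $\Sigma$. The coset $\tau W_{\rm aff}$ maps bijectively to a coset in the extended affine Weyl group of $\Sigma$, preserving length and order. Consequently:

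**(∗)** As a poset with length function, $\mathrm{Adm}$ is isomorphic to an admissible set of the split adjoint group with root system $\Sigma$, in any characteristic.

The next lemma goes back to Haines [Ha].

**Lemma 3.2.** Every $x\in\mathrm{Adm}$ of length $d-1$ lies below exactly two of the $t_\lambda$.

*Proof.* By (∗), we may work in the extended affine Weyl group. Suppose $x<t_\lambda$. Then $x=rt_\lambda$, where $r$ is the reflection in a wall separating the base alcove from its translate by $\lambda$. Let $s_\alpha$ be the linear part of $r$. Then $s_\alpha\lambda\neq\lambda$ and $x=t_{s_\alpha\lambda}r$. Comparing lengths gives $x<t_{s_\alpha\lambda}$.

If $x<t_\nu$ with $\nu\in\Lambda$, then $x=r't_\nu$ for a reflection $r'$, again with linear part $s_\alpha$. So $t_{\nu-\lambda}=r'r$, and $\nu\in\lambda+\mathbb R\alpha^\vee$. The only points of this line with the same norm as $\lambda$ are $\lambda$ and $s_\alpha\lambda$. ∎

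### An Euler characteristic

We recall the classical canonical bundle formula (cf. [BK]). By adjunction, $\omega_D(\partial D)$ has degree $-1$ on each $\Gamma_j$. Hence
$$\omega_D(\partial D)\cong\phi^*\mathcal L^{-1},\qquad \omega_{S_w}\cong\mathcal I_{\partial S_w}\otimes\mathcal L^{-1}.\tag{2}$$
The second formula follows from the first, because both sides are reflexive and $\phi$ is an isomorphism outside codimension two in $S_w$.

Put $\mathcal N=\omega_A\otimes\mathcal L$.

**Lemma 3.3.** $h^0(A,\mathcal N)=(-1)^d\sum_{w\in\mathrm{Adm}}(-1)^{\ell(w)}$.

*Proof.* Let $Z\subset A$ be a union of Schubert varieties. Let $C_w$ be a maximal cell of $Z$, and put $Z'=Z\setminus C_w$. By (S1), $S_w\cap Z'=\partial S_w$ as schemes. So (2) gives an exact sequence
$$0\to\omega_{S_w}\to\mathcal L^{-1}|_Z\to\mathcal L^{-1}|_{Z'}\to0 .$$
By (S2) and Serre duality, $\chi(\omega_{S_w})=(-1)^{\ell(w)}$. Induction gives $\chi(A,\mathcal L^{-1})=\sum_w(-1)^{\ell(w)}$. Finally, (1) and duality give $h^0(\mathcal N)=\chi(\mathcal N)=(-1)^d\chi(\mathcal L^{-1})$. ∎

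### Proof of Theorem 3.1

*Step 1: codimension one.* Let $U\subset A$ be the open union of the cells of dimension at least $d-1$, and put $U_\lambda=U\cap S_{t_\lambda}$. Each $U_\lambda$ is smooth, by normality and the Iwahori action. Normality also gives $H^0(U_\lambda,\mathcal O)=k$.

By Lemma 3.2 and (S1), exactly two components meet along a cell $C_x$ of dimension $d-1$, and their scheme-theoretic intersection there is $C_x$. So $U$ has ordinary double crossings. It is Gorenstein, and
$$\omega_U|_{U_\lambda}=\omega_{U_\lambda}(\partial S_{t_\lambda}\cap U_\lambda).$$
By (2), $\mathcal N|_{U_\lambda}$ is trivial. Choose a generator $\eta_\lambda$.

Units on an affine space are constant. So on each cell $C_x\subset U_\lambda\cap U_{\lambda'}$ we have
$$\eta_\lambda=g_x\,\eta_{\lambda'}\quad\text{with }g_x\in k^\times .$$

*Step 2: if $p=2$, then $H^0(A,\mathcal N)\ne0$.* By duality for Frobenius, a splitting of $A$ restricts to a section $\sigma$ of $\omega_U^{1-p}=\omega_U^{-1}$. Put
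$$\theta_\lambda=\sigma\eta_\lambda\in H^0(U_\lambda,\mathcal L)=H^0(S_{t_\lambda},\mathcal L).$$
We claim that $\theta_\lambda(o)\neq0$.

Let $\phi:D\to S_{t_\lambda}$ be a Demazure resolution. On the open cell, $\eta_\lambda$ is a scalar multiple of a generator of the trivial bundle $\omega_D(\partial D)\otimes\phi^*\mathcal L$. So $\sigma=\theta_\lambda/\eta_\lambda$ extends from the open cell to a section of $\omega_D^{-1}$. This section is a Frobenius splitting of $D$, since it is one on a dense open set.

At the point $\bigcap D_i$, choose coordinates $z_i$ defining the $D_i$. The local equation of the section is $z_1\cdots z_d\,\phi^*\theta_\lambda$, up to a unit. If $\theta_\lambda(o)=0$, this lies in $(z_1^2,\dots,z_d^2)$. The corresponding map $F_*\mathcal O\to\mathcal O$ then has image in the maximal ideal, which is impossible for a splitting. This proves the claim.

Rescale the $\eta_\lambda$ so that all the values $\theta_\lambda(o)$ are equal. The identity $\theta_\lambda=g_x\theta_{\lambda'}$ holds on $C_x$, hence on $S_x$, which contains $o$. Thus every $g_x$ equals $1$, and the $\eta_\lambda$ glue to a section of $\mathcal N|_U$. It extends to $A$, since $\mathcal N$ is maximal Cohen–Macaulay.

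*Step 3: arbitrary $p$.* By Lemma 3.3, $h^0(A,\mathcal N)$ depends only on $\mathrm{Adm}$ with its length function. By (∗), we may compute it for a split group in characteristic 2. So Step 2 shows that $\mathcal N$ has a nonzero section $\eta$ for every $G'$ and $p$.

Write $\eta|_{U_\lambda}=c_\lambda\eta_\lambda$ with $c_\lambda\in k$, not all zero. If $U_\lambda$ meets $U_{\lambda'}$, then $c_\lambda\ne0$ if and only if $c_{\lambda'}\neq0$. Since $A$ is connected and Cohen–Macaulay, $U$ is connected by Hartshorne's connectedness theorem. So all $c_\lambda$ are nonzero.

Thus $\eta:\mathcal O_A\to\mathcal N$ is an isomorphism on $U$. Both sheaves satisfy Serre's condition $S_2$, so it is an isomorphism. ∎

**Corollary 3.4.** If $\mathcal F$ is a nef line bundle on $A$, then $H^i(A,\mathcal F)=0$ for $i>0$.

*Proof.* Apply (1) to $\mathcal H=\mathcal L\otimes\mathcal F$. ∎

## 4. Pseudo-rationality

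### Inversion of adjunction

The next argument adapts ideas of Kawakita [Ka] and Sato–Takagi [ST]. The latter treat normal special fibres, whereas ours are usually reducible.

**Proposition 4.1.** Let $(R,\mathfrak m)$ be a complete normal Gorenstein local domain of mixed characteristic $(0,p)$ and dimension $n\ge2$. Let $\pi\in\mathfrak m$ divide $p$. Assume that Frobenius acts injectively on $H^{n-1}_{\mathfrak m}(R/\pi)$. Then $a(E)\ge v_E(\pi)-1$ for every prime divisor $E$ on a normal scheme $Y$ proper and birational over $R$.

We use the test ideals of Ma–Schwede. Let $R^+$ be an absolute integral closure of $R$, and let $\mathcal B$ be an $R^+$-algebra that is balanced big Cohen–Macaulay over $R$. For $0\neq h\in R$ and $t\in\mathbb Q_{\ge0}$, put
$$\tau_{\mathcal B}(h^t)=\mathrm{Ann}_R\ker\big(H^n_{\mathfrak m}(R)\xrightarrow{\,h^t\,}H^n_{\mathfrak m}(\mathcal B)\big).$$
By [MS, Theorem B(d)], for each $(h,t)$ there is a perfectoid such $\mathcal B$ with
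$$\tau_{\mathcal B}(h^t)\subset H^0\big(Y,\mathcal O_Y(\lceil K_{Y/R}-t\,\mathrm{div}_Y(h)\rceil)\big).\tag{3}$$
By [MS, Theorem G], any set of perfectoid big Cohen–Macaulay $R^+$-algebras maps to a single one. Passing to that algebra can only shrink the test ideals. We may therefore fix one $\mathcal B$ for which (3) holds for all $(h,t)$.

*Proof of Proposition 4.1.* The module $I=H^n_{\mathfrak m}(R)$ is an injective hull of the residue field. Its $\pi$-torsion is $I_0=H^{n-1}_{\mathfrak m}(R/\pi)$. Let
$$N=\ker\big(I_0\to H^{n-1}_{\mathfrak m}(\mathcal B/\pi)\big).$$
If $\pi,x_2,\dots,x_n$ is a system of parameters, the class $[1/x_2\cdots x_n]$ does not lie in $N$. By Matlis duality there is therefore a nonzero $c\in R/\pi$ with $cN=0$.

*Claim.* If $g\in R$ lifts $c$ and $q=p^e$ with $e\geq1$, then $\tau_{\mathcal B}((\pi g)^{1-1/q})$ contains a lift of $c$.

Call this ideal $\mathfrak t$, and let $I'\subset I$ be the kernel that defines it. By Matlis duality, $I'=\mathrm{Ann}_I(\mathfrak t)$ and $\mathrm{Ann}_R(I'\cap I_0)=\mathfrak t+\pi R$. So it suffices to show that $c\xi=0$ for every $\xi\in I'\cap I_0$.

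Write $\xi=[r/\pi x_2\cdots x_n]$ in $I$, for a suitable system of parameters. Since parameters form regular sequences on $\mathcal B$, the condition $\xi\in I'$ says that
$$(\pi g)^{1-1/q}\,r\in(\pi,x_2,\dots,x_n)\mathcal B.$$
The element $\pi$, and hence $\pi^{1/q}$, is a nonzerodivisor on $\mathcal B/(x_2,\dots,x_n)$. Cancelling gives
$$g^{1-1/q}\,r\in(\pi^{1/q},x_2,\dots,x_n)\mathcal B.$$
Take $q$-th powers, using that $\mathcal B/\pi$ has characteristic $p$. We obtain
$$g^{q-1}r^q\in(\pi,x_2^q,\dots,x_n^q)\mathcal B.$$
This says that $c^{q-1}F^e(\xi)\in N$. Hence $F^e(c\xi)=c^qF^e(\xi)=0$, and so $c\xi=0$. This proves the claim.

Put $v=v_E$. Choose $s$ with $c\notin\mathfrak m^s(R/\pi)$. The ideals $\{r\in R: v(r)\ge j\}$ have zero intersection, so by Chevalley's lemma they lie in $\mathfrak m^s$ for $j\gg0$. Thus $v$ is bounded on the set of lifts of $c$.

Choose a lift $g$ with $v(g)$ maximal, and choose $q>v(\pi g)$. The claim gives a lift $g'\in\tau_{\mathcal B}((\pi g)^{1-1/q})$. By (3),
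$$v(g)\ \ge\ v(g')\ \ge\ \lfloor(1-1/q)\,v(\pi g)\rfloor-a(E)\ \ge\ v(\pi)+v(g)-1-a(E).$$
This is the required inequality. ∎

### Proof of Theorem B

First let $M$ have Iwahori level. It is Gorenstein by Theorem A. Let $g:Y\to M$ be proper and birational with $Y$ normal, and let $E\subset Y$ be a prime divisor.

If $v_E(\pi)=0$, then $a(E)\ge0$, because the generic fibre has rational Gorenstein singularities.

If $v_E(\pi)\ge1$, choose a closed point $x\in g(E)$ and put $R=\widehat{\mathcal O}_{M,x}$. Completion is a regular morphism, so base change to $R$ preserves normality and the numbers $a(E)$ and $v_E(\pi)$. The ring $R/\pi$ is Frobenius split by (S1). Proposition 4.1 gives $a(E)\ge v_E(\pi)-1\ge0$.

Hence $K_{Y/M}\ge0$, and $g_*\omega_Y=\omega_M$.

Now let $M$ have arbitrary level, and take $f:M'\to M$ as in (M3). Let $\mathcal H$ be ample on $M$. By Corollary 3.4 and base change, $H^i(M',f^*\mathcal H^m)=0$ for $i>0$ and $m\ge0$. The Leray spectral sequence for $m\gg0$ gives $R^if_*\mathcal O_{M'}=0$ for $i>0$. Since $M$ is normal, $Rf_*\mathcal O_{M'}=\mathcal O_M$. Grothendieck duality then gives $f_*\omega_{M'}=\omega_M$.

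Given $g:Y\to M$, choose a normal proper birational model $g':Y'\to M$ dominating both $Y$ and $M'$. By the Iwahori case,
$$\omega_M=f_*\omega_{M'}=g'_*\omega_{Y'}\subset g_*\omega_Y\subset\omega_M .$$
So $M$ is pseudo-rational. ∎

**Remark 4.2.** The discrepancy computation is local, and the equality $f_*\omega_{M'}=\omega_M$ is preserved by étale base change. So Theorem B and the Gorenstein assertion of Theorem A hold for any integral model of a Shimura variety that is étale locally isomorphic to a local model.

## 5. Global +-regularity

We use three standard permanence properties of splinters.

1. *A localization of a splinter domain is a splinter.* It suffices to test finite domain extensions, and these spread out by clearing denominators.
2. *The property descends along faithfully flat extension of the base ring.* Indeed, splitting means that $\mathrm{Hom}(g_*\mathcal O_Y,\mathcal O_M)\to H^0(M,\mathcal O_M)$ is surjective, and this map commutes with flat base change.
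3. *If $f:M'\to M$ satisfies $f_*\mathcal O_{M'}=\mathcal O_M$ and $M'$ is a splinter, then so is $M$.* Pull back the cover and push forward the splitting.

By properties 2 and 3, we may assume that $M$ is a model of type (L) of Iwahori level, with special fibre $A$. We may also assume that $L$ contains the Galois closure over $F$ of the tame splitting field of $G$ used in [Le, §3].

### Moving the roots of the Eisenstein polynomial

**Proposition 5.1.** For some $n$, put $P=O[y_1,\dots,y_n]_{(\pi,y_1,\dots,y_n)}$. There exist a flat projective $P$-scheme $\mathcal M$, a homogeneous polynomial $\delta\in O[y]$ that is nonzero modulo $\pi$, and a point $y^0\in(\pi O)^n$ with $\delta(y^0)\ne0$, such that:

1. the pullback of $\mathcal M$ along $y\mapsto y^0$ is $M$;
2. $\mathcal M[1/\delta]\cong X\otimes_OP[1/\delta]$, where $X$ is flat and projective over $O$. Its fibres are normal Schubert varieties in the affine Grassmannian of a split group whose derived group has fundamental group of order prime to $p$.

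*Proof.* The scheme $M$ is a product of local models for totally ramified extensions [Le, §4.2]. The proposition passes to products, using disjoint sets of variables. So assume that $K/F$ is totally ramified, of degree $n$.

*Levin's construction.* After base change to $O$, the data of [Le, §§3–4] are as follows.

- There is a smooth affine group $\mathcal G$ over $O[u]$. Over $O[v^{\pm1}]$, where $v^e=u$ and $p\nmid e$, it is identified with a constant split group $H$ with maximal torus $T$.
- There is a homomorphism $\mathcal T\to\mathcal G$. Here $\mathcal T$ is the fibrewise neutral component of $(\mathrm{Res}_{O[v]/O[u]}T)^\gamma$, and $\gamma$ generates the inertia group, acting on $T$ and by $v\mapsto\zeta v$.
- The Eisenstein polynomial of $K/F$ factors as $Q=\prod_i(u-(y_i^0)^e)$, with distinct nonzero roots.
- $M$ is the closure of a product $\prod_iS_H(\mu_i)_L$ of Schubert varieties, with $\mu_i$ dominant. The closure is taken in the space of $\mathcal G$-torsors on the affine line trivialized away from $Q=0$.
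- $A$ is the admissible locus of $\sum_i\mu_i$.

Let $X$ be the product of the flat closures of the $S_H(\mu_i)_L$ in $\mathrm{Gr}_{H,O}$. Since $p\nmid|\pi_1(H_{\rm der})|$, its fibres are the corresponding normal Schubert varieties. This is the split hyperspecial case of the main theorem of [PZ].

*The family where $\delta\neq0$.* Put
$$\mathbf Q=\prod_i(u-y_i^e),\qquad\delta=\prod_iy_i\prod_{i<j}(y_i^e-y_j^e).$$
Let $\mathbf{Gr}_{\mathcal G}$ be the functor over $P$ of $\mathcal G$-torsors on the affine line trivialized away from $\mathbf Q=0$.

A closed embedding $\mathcal G\subset\mathrm{GL}_m$, as in [Le, §4.1], gives a monomorphism $\mathbf{Gr}_{\mathcal G}\to\mathbf{Gr}_{\mathrm{GL}_m}$. The target is the union of the projective $P$-schemes $Z_h$ of lattices lying between $\mathbf Q^h$ and $\mathbf Q^{-h}$ times the standard lattice. The positive loop group of $\mathcal G$ acts on $Z_h$ through the smooth $P$-group
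$$J=\mathrm{Res}_{(P[u]/\mathbf Q^{2h})/P}\,\mathcal G.$$

Over $P[1/\delta]$, the divisors $u=y_i^e$ are disjoint from one another and from $u=0$. The map $u=v^e$ identifies their formal neighbourhoods with those of $v=y_i$. Hence
$$\mathbf{Gr}_{\mathcal G}[1/\delta]\cong\mathrm{Gr}_H^n\otimes_OP[1/\delta].$$
This makes $X\otimes_OP[1/\delta]$ a $J$-stable closed subscheme of $Z[1/\delta]$, where $Z=Z_h$ and $h\gg0$.

Its fibre at the $L$-point $y^0$ is $M_L$. The scheme $M$ is flat, and is a closed subscheme of the pullback of $Z$ along $y^0$. So the Hilbert polynomial of our family is that of $A\subset Z_k$.

*Sections.* For $w\in W_0$, put
$$s_w=\prod_i\mathrm{Nm}\big((w\mu_i)(v-y_i)\big)\in\mathcal T\big(P[u][1/\mathbf Q]\big),\qquad \mathrm{Nm}=\prod_{j=0}^{e-1}\gamma^j .$$
The norm lands in $\mathcal T$ because $\mathrm{Res}_{O[v]/O[u]}T$ has connected fibres. These are the sections of [Le, §4.2], with the roots made variable. We regard them as $P$-points of $\mathbf{Gr}_{\mathcal G}$.

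After inverting $\delta$, each factor $\zeta^jv-y_{i'}$ other than $v-y_i$ is a unit along $v=y_i$. So $s_w$ is the point of $\mathrm{Gr}_H^n$ given by $(w\mu_i)_i$, which lies in $X$.

At the closed point of $P$, the section $s_w$ becomes $\mathrm{Nm}\big((w\sum_i\mu_i)(v)\big)$. This represents the translation by the class of $w\sum_i\mu_i$. Thus the $s_w$ meet every maximal cell of $A$.

*Extension over $P$.* Let $\Gamma$ be the reduced closure of our $P[1/\delta]$-point in the Hilbert scheme of $Z/P$. It is integral, and projective and birational over $P$. Let $\mathcal M_\Gamma$ be the universal family over it. By flatness of $J$ and of $\mathcal M_\Gamma$, this family is $J$-stable. It contains the sections $s_w$, since it does so generically.

The fibre of $\mathcal M_\Gamma$ at a closed point of $\Gamma$ is therefore a closed subscheme of $Z_k$ containing all the maximal cells of $A$. So it contains the reduced scheme $A$. It has the same Hilbert polynomial, and hence equals $A$.

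It follows that the closed fibre of $\Gamma\to\mathrm{Spec}\,P$ is a single point. This morphism is thus finite and birational, and it is an isomorphism because $P$ is normal.

Put $\mathcal M=\mathcal M_\Gamma$. Its pullback along $y^0$ is a flat closed subscheme with generic fibre $M_L$, so it equals $M$. ∎

### Nearby members of the family are isomorphic

**Lemma 5.2.** There is an integer $N\ge1$ with the following property. Let $O'$ be a discrete valuation ring dominating $O$, and let $y'\in(O')^n$ satisfy $y'\equiv y^0\pmod{\pi^N}$. Then the pullback $\mathcal M_{y'}$ is isomorphic to $M\otimes_OO'$.

*Proof.* Embed $\mathcal M$ in $\mathbb P^r_P$. After a Veronese embedding, we may assume that the coordinates span $H^0(M_L,\mathcal O(1))$.

The ring $P_\eta=P[1/\pi\delta]$ is a localization of $L[y]$, and $X_L$ is normal. So $\mathrm{Cl}(X_L)\to\mathrm{Cl}(X_L\otimes_LP_\eta)$ is surjective. Hence $\mathcal O(1)$ on $X_L\otimes_LP_\eta$ is pulled back from a sheaf $\mathcal F$ on $X_L$, which is invertible by faithful flatness.

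Put $V=H^0(X_L,\mathcal F)$. The coordinates become elements $\sigma_0,\dots,\sigma_r$ of $V\otimes_LP_\eta$. After multiplying them by a common power of $\delta$, they lie in $V\otimes_OP$.

The $\sigma_j(y^0)$ span an $O$-lattice $V_0\subset V$. The flat scheme $M$ is the closure of $X_L$ in $\mathbb P(V_0)\subset\mathbb P^r_O$.

Choose $h\geq 0$ such that all $\sigma_j$ lie in $\pi^{-h}V_0\otimes_OP$. Take $N$ larger than $h$ and larger than the valuation of $\delta(y^0)$. Then $\delta(y')\ne0$, and
$$\sigma_j(y')-\sigma_j(y^0)\in\pi V_0\otimes_OO'.$$
By Nakayama's lemma, the $\sigma_j(y')$ span $V_0\otimes_OO'$. So the flat scheme $\mathcal M_{y'}$ is the closure of $X_{\mathrm{Frac}\,O'}$ in $\mathbb P(V_0\otimes_OO')$. Schematic closure commutes with flat base change, so this is $M\otimes_OO'$. ∎

### Proof of Theorem C

We use three results from the literature.

**(F1)** Let a split group over an algebraically closed field of characteristic $p$ have derived group with fundamental group of order prime to $p$. Then the Schubert varieties in its affine Grassmannian are globally $F$-regular [Ca]. Hence their section rings for ample line bundles are strongly $F$-regular [Sm].

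**(F2)** (Schwede–Singh [HMS, Appendix]; see [FHLR, Lemma 3.2].) Let $S$ be an $F$-finite Noetherian local ring, and let $a$ be a nonzerodivisor in its maximal ideal. If $S/a$ is $F$-injective and $S[1/a]$ is $F$-rational, then $S$ is $F$-rational.

**(F3)** ([MS, §3].) Let $(S,\mathfrak n)$ be a complete Noetherian local ring, and let $b\in\mathfrak n$ be a nonzerodivisor with $S/b$ $F$-rational. Then $H^{\dim S}_{\mathfrak n}(S)\to H^{\dim S}_{\mathfrak n}(\mathcal B)$ is injective for every big Cohen–Macaulay $S$-algebra $\mathcal B$.

*Step 1: a two-dimensional base.* Put
$$B=O[\![a,b]\!]/(ab-\pi).$$
This is a regular local ring with parameters $a,b$. Take $N$ as in Lemma 5.2, and choose $c\in O^n$ with $\delta(c)\in O^\times$. Define
$$P\to B,\qquad y_i\mapsto y_i^0+c_ia^N,$$
and put $\mathcal X=\mathcal M\otimes_PB$. The closed fibre of $\mathcal X$ is $A$. The family has two further properties.

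- **(i)** In $B/b=k[\![a]\!]$, the polynomial $\delta$ becomes a unit times a power of $a$. So the generic fibre of $\mathcal X\otimes_B B/b$ is $X_k\otimes_kk(\!(a)\!)$.
- **(ii)** In the discrete valuation ring $O'=B_{(a)}$, the element $b$ is a unit and $a=\pi/b$. By Lemma 5.2, $\mathcal X\otimes_BO'\cong M\otimes_OO'$.

*Step 2: the anticanonical cone.* By Theorem 3.1, the morphism $\mathcal X\to\mathrm{Spec}\,B$ is Gorenstein and $\omega_{\mathcal X/B}^{-1}$ is ample. Consider the finitely generated $B$-algebra
$$\mathcal R=\bigoplus_{m\ge0}H^0(\mathcal X,\omega_{\mathcal X/B}^{-m}).$$
By Corollary 3.4, each summand is free over $B$ and commutes with arbitrary base change. In particular,
$$\mathcal R/(a,b)=R_A:=\bigoplus_{m\geq0}H^0(A,\mathcal L^m).$$

The local cohomology of $R_A$ at the vertex vanishes in degrees $0$ and $1$. In degree $i+1\ge2$ it is $\bigoplus_{m\in\mathbb Z}H^i(A,\mathcal L^m)$. By (1), duality and Corollary 3.4, this vanishes for $0<i<d$. So $R_A$ is Cohen–Macaulay.

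Its canonical module is $\bigoplus_mH^0(A,\omega_A\otimes\mathcal L^m)=R_A(-1)$, so it is Gorenstein. It is $F$-injective at the vertex because $A$ is Frobenius split.

Let $(S,\mathfrak n)$ be the localization of $\mathcal R$ at $(a,b)+\mathcal R_{>0}$. Since $a,b$ is a regular sequence, $S$ is Gorenstein.

By (i), $(S/b)[1/a]$ is a localization of a section ring of $X_k\otimes_kk(\!(a)\!)$. By (F1) and faithfully flat descent from the algebraic closure of $k(\!(a)\!)$, it is strongly $F$-regular, hence $F$-rational. By (F2), $S/b$ is $F$-rational. So is its completion, by excellence. In particular, $S$ and $\widehat S$ are normal domains.

*Step 3: $S$ is a splinter.* Let $S\subset S'$ be a finite extension. Some quotient of $S'\otimes_S\widehat S$ is a domain that is finite over $\widehat S$ and contains it. This domain has a big Cohen–Macaulay algebra [An].

By (F3), the map
$$H^{\dim S}_{\mathfrak n}(S)\to H^{\dim S}_{\mathfrak n}(S)\otimes_SS'$$
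is therefore injective. Since $S$ is Gorenstein, Matlis duality shows that evaluation $\mathrm{Hom}_S(S',S)\to S$ is surjective. So the extension splits.

*Step 4: return to $M$.* Put $R=\bigoplus_{m\ge0}H^0(M,\omega_{M/O}^{-m})$ and $\mathfrak m=(\pi)+R_{>0}$. By (ii),
$$\mathcal R\otimes_BO'\cong R\otimes_OO'$$
as graded rings. So the localization of $S$ at the prime $(a)+\mathcal R_{>0}$ is faithfully flat over $R_{\mathfrak m}$. By permanence properties 1 and 2, $R_{\mathfrak m}$ is a splinter.

Let $g:Y\to M$ be finite and surjective. Then $R'=\bigoplus_{m\ge0}H^0(Y,g^*\omega_{M/O}^{-m})$ is a finite graded extension of $R$. The image of evaluation $\mathrm{Hom}_R(R',R)\to R$ is a homogeneous ideal not contained in $\mathfrak m$, so it is all of $R$.

The degree-zero part of a retraction $R'\to R$ is again a retraction. Sheafifying it splits $\mathcal O_M\to g_*\mathcal O_Y$. Hence $M$ is globally +-regular.

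Finally, a finite domain extension of $\mathcal O_{M,x}$ is contained in $(g_*\mathcal O_Y)_x$, where $Y$ is the normalization of $M$ in its fraction field. So the local rings of $M$ are splinters. ∎

**Remark 5.3.** The local properties used for Theorem B do not imply the splinter property. Let $O=W(\overline{\mathbb F}_3)$ and $S=O[x,y,z]/(xyz-3)$. Let $R$ be the ring of invariants under cyclic permutation of the variables.

The ring $R$ is a hypersurface, generated by $x+y+z$, $xy+yz+zx$ and $x^2y+y^2z+z^2x$. The ring $R[1/3]$ has quotient singularities, which are rational. The ring $R/3$ is the ring of invariants of $S/3$, and it inherits the monomial Frobenius splitting.

However, $R\to S$ is étale in codimension one, so $\mathrm{Hom}_R(S,R)$ is generated over $S$ by the trace. The trace takes values in $(x,y,z)S\cap R$. Hence $R\to S$ does not split.
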